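# Fluctuation-induced first-order transition in quasi-one-dimensional frustrated XY and Heisenberg antiferromagnets: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** A first-order transition is proved to occur in a stacked triangular antiferromagnet of unit spins with purely bilinear, translation-invariant exchange. The planes have nearest-neighbor antiferromagnetic coupling only. The much stronger axial coupling is ferromagnetic and is a suitably chosen finite sum of decaying exponentials. Although mean-field theory gives a continuous transition, there is a latent heat and a jump in the 120° order. The result holds for XY and Heisenberg spins, and for any number of components from 2 to 21. The proof follows the runaway renormalization-group flow from the physical bare couplings, with control of all errors.

---

Since the first $4-\epsilon$ renormalization-group (RG) calculations [1], it has been suspected that fluctuations drive the ordering of the stacked triangular antiferromagnet first order. Kawamura proposed instead a continuous transition in a new chiral universality class [2]. Plumer and Mailhot [3] (called PM below) gave the first Monte Carlo evidence for a weak first-order transition, using XY spins with an axial coupling ten times the planar one. Their case rested on finite-size scaling, since their energy histograms had a single peak. Reported here is a proof of a first-order transition in a quasi-one-dimensional model with the same spins, the same planes and the same symmetry. Only the form of the ferromagnetic axial exchange is changed.

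Much has been learned since PM. Double-peaked histograms were found for rigid triangles [4], and later for unconstrained spins on large lattices [5]. The functional RG and the six-loop $\epsilon$ expansion find a stable chiral fixed point only for $N\gtrsim6$ spin components [6]. The conformal bootstrap excludes it for $N<3.78$, under assumptions on the operator spectrum [7]. Fixed-dimension series and some simulations favor a continuous transition [8], although ten-loop results cast doubt on those fixed points [9]. None of this work proves that a transition is discontinuous. The closest rigorous results require strongly nonlinear interactions [10], or a mean-field theory that is already first order [11]. Neither condition holds below, and I know of no earlier proof for an unconstrained bilinear model on this lattice.

Consider unit spins $S_x\in\mathbb R^N$ at the sites $x=(x_\perp,z)$, with

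$$H=J_\perp\sum_{\langle xy\rangle}S_x\cdot S_y-\frac12\sum_{x_\perp,z,z'}J_\parallel(z-z')\,S_{x_\perp,z}\cdot S_{x_\perp,z'} .\tag1$$

The first sum runs over nearest-neighbor bonds in the planes. Given an elementary triangle and a block of $\ell$ consecutive layers, let $M=(M_A,M_B,M_C)$ be the average spins on the three chains. Let $|M|^2$ be their mean square.

**Theorem.** *Let $2\le N\le21$ and $\varepsilon>0$. There are a finite sum $J_\parallel(z)=\sum_ic_ie^{-\kappa_i|z|}$ with $c_i,\kappa_i>0$, a coupling $0<J_\perp<\varepsilon\sum_{z\ne0}J_\parallel(z)$, and positive $\beta_t,\ell,\sigma$ with the following property. At inverse temperature $\beta_t$, the model (1) has two periodic Gibbs states with different energies per spin.*

*(a) In the first, $|M|\le\varepsilon\sigma$ with probability at least $1-\varepsilon$.*

*(b) In the second, with probability at least $1-\varepsilon$, $|M|\ge\sigma$ and $M$ is within $\varepsilon|M|$ of three vectors of equal length at $120°$. For $N=2$ their sense of rotation can be fixed, so this state has long-range chiral order.*

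The exchange is built from $n$ length scales, with a dimensionless coupling $\delta/(n+1-j)$ at scale $j$. Because the harmonic series diverges, the RG flow can run for as long as needed at weak coupling. Yet the coupling at early scales is so small that large fields there are negligible, even compared with the free energy of the last scale. The effective potential can therefore be bounded on both sides using a functional with a small Hessian. Two-sided bounds of this kind go back to Ref. [12], and the mass is tuned by nested intervals as in Ref. [13].

Constants are fixed in this order: a large $L$, a compact range for a parameter $g>0$, large numbers $A_0,A_1,A_2,A_3$, and a small $\eta$. The symbol $C_0$ denotes constants that depend only on $N$. Constants $C,c$ never depend on $\eta$, $j$ or the volume, and in Lemma 1 they do not depend on $A_2,A_3$. The notation $o(\cdot)$ refers to $\eta\to0$.

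Put $\delta=\eta^2$, $n=\lceil e^{1/\delta}\rceil$ and $m_0=\eta/A_3$. For $0\le j\le n$ put

$$\ell_j=L^j,\quad \mu_j=\frac\eta{\ell_j},\quad a_j=\eta^{1/2}\mu_j,\quad \delta_j=\frac{\delta}{n+1-j},\quad R_j=\frac1{g\,\delta_j\mu_j^4\ell_j^2}.\tag2$$

Then $\sum_j\delta_j=1+o(1)$ and $L^2/2\le R_j/R_{j-1}\le L^2$. With $s=2-2\cos k_z$, define

$$\Omega(k_z)=\mu_0^2R_0^2s+\sum_{j=1}^n\frac{\mu_j^2R_j^2s}{1+R_j^2s},\qquad \hat J=\frac1{1+m_0^2\mu_n^2+\Omega}.$$

The couplings are

$$J_\perp=\delta,\qquad J_\parallel=J+\lambda\kappa_R,\qquad \kappa_R(z)\propto e^{-|z|/R},\quad\textstyle\sum_z\kappa_R=1,\tag3$$

where $\lambda$ and $R$ are chosen last. As a function of $s$, $1/\hat J$ is rational, increasing between its poles, and positive for $s\ge0$. Hence $\hat J$ is a positive combination of terms $1/(s+s_i)$ with $s_i>0$, and $J_\parallel$ has the stated form. Also $\sum_{z\neq0}J_\parallel(z)=1+o(1)$.

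The reference system $\lambda=0$ is treated first, on a large torus $\Lambda$ with hexagonal symmetry. Let $P(h)$ be its pressure with the weight $e^{(h,S)}$, for a three-sublattice field $h$. Let $\omega(k_\perp)\ge0$ be 3 plus the symbol of the planar adjacency matrix. It vanishes, quadratically, only at the zone corners $\pm K$. Write $\mathcal K$ for the space of fields $\sqrt2\,\mathrm{Re}(\Phi e^{iKx})$ with $\Phi\in\mathbb C^N$.

Let $W[h]=\log\langle e^{(h,S)}\rangle$ for uncoupled planes. A Gaussian transformation of the axial exchange gives, up to a constant,

$$|\Lambda|P(\sqrt\beta h)=\tfrac12\big(h,(J^{-1}GJ^{-1}-J^{-1})h\big)+\log\mathbb E\,e^{-V[GJ^{-1}h+\zeta]},\tag4$$

$$V[\psi]=\tfrac12(\psi,(1-\delta\omega)\psi)-W[\sqrt\beta\psi],\qquad \hat G=\frac1{m_0^2\mu_n^2+\delta\omega+\Omega}.$$

Here $\zeta$ is Gaussian with covariance $G$. The shift $GJ^{-1}h$ is an element of $\mathcal K$ plus a constant $b$. Only $|b|\le\mu_n^2/\delta$ and $|\beta-N|\le4N\delta$ will be needed.

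Take a smooth decreasing $\chi$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Set $\chi_0=1$ and

$$\chi_j=\sum_\pm\chi(\ell_j|k_\perp\mp K|)\,\chi(R_j|k_z|),\qquad G_j=(\chi_{j-1}-\chi_j)G.$$

Let $\Pi_j$ be the multiplier $\chi_j$ with its arguments halved. With independent $\zeta_i$ of covariance $G_i$, define

$$V_j[\psi]=-\log\mathbb E\,e^{-V[\psi+b+\zeta_1+\dots+\zeta_j]}.$$

For nonzero axial momenta $k$, introduce the pseudometrics

$$d_k(x)^2=\frac{|x_\perp|^2}{\delta}+\frac{1-\cos kz}{\Omega(k)}.$$

Cosine weights of this type are familiar from the lace expansion. A translation-invariant kernel has the norm

$$\|Z\|_j=\sup_k\sum_{x_2,\dots,x_r}|Z(x_1,\dots,x_r)|\,\big(1+\mu_j\,\mathrm{diam}_k\{x_i\}\big)^2 .$$

This norm is submultiplicative when kernels are joined by a line. For a functional $Y$, let $Y^{(r)}$ be the kernel of suprema, over the field, of its $r$th partial derivatives. Let $Y^{[r]}$ be its Taylor term of degree $r$ at zero. "Invariant" will mean invariant under $O(N)$ and all lattice symmetries.

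One has $\Omega(k)\ge\mu_j^2\min(1,R_j^2k^2)/C_0$ for all $k$, and $\Omega(k)\le C_0\mu_j^2$ for $|k|\le1/R_j$. With $\rho_j=\min(1,|x_\perp|/\ell_j+|z|/R_j)$, it follows that

$$\mu_jd_k\le C_0\Big(1+\frac{|x_\perp|}{\ell_j}+\frac{|z|}{R_j}\Big),\qquad \rho_j^2\le C_0\mu_j^2\operatorname*{avg}_{|k|\le1/R_j}d_k^2 .\tag5$$

In particular $\|\Pi_j\|_j\le C_0$. Moreover,

$$G_j(0)\le C\delta_j\mu_j^2,\qquad\|G_j\|_{j-1}\le C\mu_j^{-2}.\tag6$$

The first bound follows by integrating the symbol. For the second, split the symbol using $\chi(R_j|k_z|)$. Where $|k_z|\ge1/R_j$, it is smooth on the scale $(\ell_j^{-1},R_j^{-1})$, and integration by parts and (5) apply. In the other part, $E=m_0^2\mu_n^2+\delta\omega\ge c\mu_j^2$. There $(E+\Omega)^{-1}$ is a positive kernel in $z$, with sum $1/E$ and with $(1-\cos kz)$-moment at most $\Omega(k)/E^2$. It then suffices to integrate by parts in $k_\perp$.

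Two localization bounds are needed. Let $Z$ be an invariant quartic form vanishing on $\mathcal K$. Let $q$ be an invariant quadratic kernel, and put $y(q)=\sup_k\sum_x|q(x)|d_k(x)^2$. Then

$$\|Z\circ\Pi_j\|_j\le C_0L^{-1}\|Z\|_{j-1},\qquad\|\Pi_j(q-\hat q(K))\Pi_j\|_j\le C_0\mu_j^2\,y(q).\tag7$$

To see this, write $\Pi_j(x)=\sum_\pm e^{\pm iKx}\pi(x)$, with $\pi$ smooth at scale $j$. In $Z\circ\Pi_j$, move the four factors $\pi$ to the point $x_1$. The resulting terms with zero total momentum vanish by hypothesis. The others vanish on summing over $x_1$, because $\pi$ has a narrow spectrum. The move costs $C_0(\rho_j+\mu_j^2\mathrm{diam}_k^2)$, and (5) supplies the factor $L^{-1}$. For $q$, the first-order term of the same move cancels under threefold rotation and $z\to-z$, leaving $C_0(\rho_j^2+\mu_j^2d_k^2)$.

On $\mathcal K$, every invariant quartic form equals $u|\Phi|^4+v|\Phi\cdot\Phi|^2$ per site. These values are reproduced by $Q=\sum_eQ_e$, summed over planar bonds $e=\langle xy\rangle$, where

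$$Q_e=\frac u6\big(|\psi_x|^4+|\psi_y|^4\big)+\frac{2v-u}9\big(|\psi_x|^2-|\psi_y|^2\big)^2 .$$

Put $\psi_e=(\psi_x,\psi_y)$ and $Q^a=\sum_eQ_e\,f(|\psi_e|/a)$. Here $f$ is smooth and nonincreasing, with $f=1$ on $[0,1]$ and $f(r)=r^{-2}$ for $r\ge2$. The $r$th derivatives of $Q^a$ are $O(a^{4-r})$ for $r\ge2$.

Let $T_a\psi=aT(\psi/a)$ act sitewise. The map $T$ is smooth and radial, has bounded derivatives, equals the identity for $|\psi|\le3$, and obeys $|T\psi|\le\min(|\psi|,4)$.

The constant $b$ is carried by a second field $\varphi$ that is never integrated. Write $\Psi=(\psi,\varphi)$, $\Theta_j\Psi=(\Pi_j\psi,L^{-1/2}\varphi)$ and $b_j=\delta^{-1}L^{j/2}b$. Then $|b_j|\le\eta^{10}\mu_n$ for all $j\le n$.

**Lemma 1.** *For suitable $g$ there is an interval of $\beta$ on which the following holds. There are constants $c_j$, independent of $b$, and invariant functionals*

$$Y_j[\Psi]=\tfrac12(\Psi,q_j\Psi)+Q_j^{a_j}[\psi]+X_j[\Psi],$$

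*where $Q_j$ has couplings $(u_j,v_j)$ and $X_j$ vanishes to third order at zero, with*

$$\|q_j\|_j\le C\delta\mu_j^2,\quad\|X_j^{[4]}\|_j\le C\delta,\quad\|X_j^{(r)}\|_j\le A_0\eta a_j^{4-r}\quad(2\le r\le8).\tag8$$

*For $\psi$ with spectrum in the support of $\chi_j$,*

$$V_j[\psi]-c_j|\Lambda|\ \ge\ Y_j[\psi,b_j]-C|b|^2|\Lambda|,\tag9$$

$$V_j[\psi]-c_j|\Lambda|\ \le\ Y_j[\psi,0]+\mathcal P_j[\psi]+e_j|\Lambda|\qquad\text{if } b=0.\tag{10}$$

*Here $\mathcal P_j=C_0a_j^{-2}\sum_x(|\psi_x|-a_j/4)_+^6$ and $e_n\le\mu_n^4e^{-c/\eta}$. At the last step, $u_n\asymp A_2\eta$ and $v_n\asymp1$. The mass $\nu_n=\hat q_n(K)$ is continuous in $\beta$ and covers $[-A_1\delta\mu_n^2,A_1\delta\mu_n^2]$.*

*Proof.* The induction also carries the bounds $|\nu_j|\le A_1\delta\mu_j^2$ and

$$\big\|X_j^{[6]}+\tfrac12(\nabla Q_j,G_{\le j}\nabla Q_j)\circ\Pi_j\big\|_j\le C\eta\mu_j^{-2},\tag{11}$$

where $G_{\le j}=G_1+\dots+G_j$. A bar will denote convolution with a symmetric probability kernel that does not depend on the field.

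One elementary bound is used repeatedly. Suppose that $|\varphi|\le a$ and $|\partial X/\partial\psi_x|\le\overline{\gamma(|\psi|)}_x$ with $\gamma$ increasing. Then

$$|X[\Psi]-X[T_a\Psi]|\le2\sum_{|\psi_x|>3a}|\psi_x|\,\gamma(|\psi_x|).\tag{12}$$

This follows by integrating along the segment between the two fields and using $r\gamma(r')\le r\gamma(r)+r'\gamma(r')1_{r'>r}$.

For $j=0$, the high-temperature expansion [14] applies to $W$, uniformly in the field. It shows that $W$ differs from its single-site part by a functional whose derivatives of orders 2 to 8 are $O(\delta)$ in norm. Its first-order term gives

$$\nu_0=1-\beta/N-3\delta+O(\delta^2),$$

with an off-diagonal part of $q_0$ that is $O(\delta^2)$. Thus $y(q_0)=O(\delta)$.

Beyond its quadratic term, the single-site part of $V$ is

$$\vartheta(\psi)=\frac{\beta|\psi|^2}{2N}-\log\int e^{\sqrt\beta\,\psi\cdot S}dS=u_0|\psi|^4+O(|\psi|^6),\qquad u_0=\frac{\beta^2}{4N^2(N+2)} .$$

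Termwise comparison of the two exponential series shows that $\vartheta>0$ for $\psi\ne0$. Hence $\vartheta\ge c\min(|\psi|^4,|\psi|^2)$.

Take $v_0=u_0/2$. Subtract from $V[\psi+\delta\varphi]$ its constant term, its quadratic term and $u_0\sum|\psi_x|^4$. Let $X_0$ be the result composed with $T_{a_0}$. Bounds (8) and (11) are immediate.

Relative to $Y_0$, the single-site terms leave a nonnegative surplus. It is at least $c\min(|\psi_x|^4,|\psi_x|^2)$ at each site with $|\psi_x|>3a_0$. The other terms obey (12) with $\gamma(r)=C\delta(a_0^3+\min(r,r^3))$, so the surplus absorbs them. This proves (9). The total difference is at most $C_0\sum|\psi_x|^4\,1_{|\psi_x|>a_0/2}$, which proves (10).

Now let $j\ge1$. Abbreviate $Y,Q,q,a,\mu$ for the objects at scale $j-1$, and use the norm of that scale. The functional $U_t=-\log\mathbb E\,e^{-Y[\psi+\sqrt t\zeta_j,\varphi]}$ solves Polchinski's equation [15],

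$$\partial_tU=\tfrac12\Delta U-\tfrac12(\nabla U,G_j\nabla U),\qquad\Delta=(\nabla,G_j\nabla).\tag{13}$$

Let $\langle\cdot\rangle$ be the tilted measure in the integral defining $U_t$. Differentiate (13) $r$ times and apply Duhamel's formula. This gives $\partial^rU_t=\langle\partial^rY\rangle$, minus time integrals of averages of tree terms $\partial^{i+1}U\,G_j\,\partial^{r-i+1}U$ with $1\le i<r$.

Since $\|Y^{(2)}\|\,\|G_j\|\le C\eta$, continuity in $t$ and induction on $r$ give

$$\|U_t^{(r)}\|\le C_0a^{4-r}\qquad(2\le r\le8).$$

The tree terms are then at most $C\eta a^{4-r}$.

The tilted measure is uniformly log-concave. So $\zeta_x-\langle\zeta_x\rangle$ is sub-Gaussian with variance at most $C\delta_j\mu^2\le C\eta a^2$ [16]. Its mean is a multiple of $G_j\nabla U_t$, by integration by parts, so $|\langle\zeta_x\rangle|\le C\eta\overline{|\Psi|}_x$. Expand $Q^a$ and $\nabla Y$ about the mean. This yields

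$$\big\|\big(U_t-Q-\tfrac12(\Psi,q\Psi)\big)^{(r)}\big\|\le(A_0+C)\eta a^{4-r}\quad\text{on }\sup|\Psi|\le a/4,\tag{14}$$

$$|\nabla_x(U_1-Q^a)|\le C\eta a^2\big(a+\overline{|\Psi|}_x\big)\quad\text{for all }\Psi.\tag{15}$$

The constant $C$ in (14) does not depend on $A_0$.

Define $Q_j$ to agree with $U_1^{[4]}$ on $\mathcal K$, at $\varphi=0$. Let $q_j$ be the $\psi\psi$ part of $U_1^{[2]}$, filtered by $\Pi_j$. Put

$$X'=U_1-U_1[0]-U_1^{[2]}-Q_j^a,\qquad X_j=X'\circ\Theta_j\circ T_{a_j}.$$

The Taylor terms of (13) satisfy

$$\begin{aligned}
\partial_tU^{[2]}&=\tfrac12\Delta U^{[4]}-\tfrac12(\nabla U^{[2]},G_j\nabla U^{[2]}),\\
\partial_tU^{[4]}&=\tfrac12\Delta U^{[6]}-(\nabla U^{[2]},G_j\nabla U^{[4]}),\\
\partial_tU^{[6]}&=\tfrac12\Delta U^{[8]}-(\nabla U^{[2]},G_j\nabla U^{[6]})-\tfrac12(\nabla U^{[4]},G_j\nabla U^{[4]}).
\end{aligned}\tag{16}$$

By (6) and (14), the right side of the last line is $-\frac12(\nabla Q,G_j\nabla Q)+O(\eta\mu^{-2})$. Filtering multiplies the old error in (11) by $C_0$, while the allowed error grows by $L^2$. So (11) is reproduced.

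In the first line of (16), the symbol of the tree term contains the factor $\hat G_j$. It therefore vanishes at $K$ and is removed by $\Pi_{j+1}$. Consequently

$$q_j=\Pi_j\big(q_j^\flat+O(\delta^2\mu^2)\big)\Pi_j,$$

where $q_j^\flat$ is $q_0$ plus the accumulated terms $\frac12\Delta U^{[4]}$.

Let $y_j=\max_{i\le j}y(q_i^\flat)$ and $z_j=\|X_j^{[4]}\|_j$. By (7), $\|q_j\|_j\le C(A_1\delta+y_j)\mu_j^2$. The second line of (16) gives

$$\|U_t^{[4]}-Q\|\le z_{j-1}+C(A_1\delta+y_{j-1}).$$

Now apply (7) to the quartic term. Terms containing $\varphi$ instead gain a factor $L^{-1/2}$ from $\Theta_j$. Also $\Delta Q$ is a nearest-neighbor planar kernel of size $C\delta_j\mu^2$. Thus

$$z_j\le\tfrac12z_{j-1}+C(A_1\delta+y_{j-1}),$$

$$y_j\le y_{j-1}+C\delta_j\big(z_{j-1}+A_1\delta+y_{j-1}+L^{-2j}\big).$$

Since $\sum\delta_j\le2$, Gronwall's inequality gives $y_j,z_j\le C\delta$.

For the last bound in (8), apply (14) with $r=6,7,8$, and Taylor's formula for $r<6$. Since $a=La_j$,

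$$\|X_j^{(r)}\|_j\le C_0\big[z_j+(A_0+C)\eta L^{-2}\big]a_j^{4-r}.$$

This is sufficient when $L$, and then $A_0$, are large.

Finally, $|\nu_j-\nu_{j-1}|\le C\delta_j\mu_j^2$ with $C$ independent of $A_1$. For large $A_1$, the interval of $\beta$ can therefore be shrunk so that $\nu_j$ covers exactly its allowed range.

Next consider the couplings. The first step changes them by $O(\delta)$. For $j\ge2$, evaluate the second line of (16) on $\mathcal K$, where $X_{j-1}^{[4]}$ vanishes, and insert (11). Every term in which a single line carries momentum $\pm K$ drops out. What remains is the change of

$$-\tfrac14\mathrm{Tr}\,(Q''G_{\le j}\,Q''G_{\le j})$$

from $j-1$ to $j$, with an error $O(\delta_j\eta)$ per site.

Lines near $k_\perp=0$, the momentum dependence of the vertices, and the trigonal distortion of $\omega$ together contribute $O(\delta_jL^{-j})$. The main term is $-\frac14B_j\,\mathrm{tr}\,\mathsf H^2$. Here $\mathsf H$ is the Hessian of $u|\Phi|^4+v|\Phi\cdot\Phi|^2$ on $\mathbb R^{2N}$, and

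$$B_j=\frac12\int\frac{d^3k}{(2\pi)^3}\big(\hat G_{\le j}^2-\hat G_{\le j-1}^2\big)\asymp g\delta_j,$$

with constants independent of $g$.

For a unit $\Phi$ with $\Phi\cdot\Phi=0$, the eigenvalues of $\mathsf H$ are $12u$, $4u+8v$ (twice) and $4u$ ($2N-3$ times). For a real unit $\Phi$, they are $12(u+v)$, $4(u+v)$ ($N$ times) and $4(u-v)$ ($N-1$ times). So the recursion is an Euler scheme, with steps $8B_j$, for the known one-loop equations [1,2]

$$\dot u=-(N+4)u^2-4uv-4v^2,\qquad\dot v=-6uv-Nv^2.\tag{17}$$

The accumulated error is $O(\eta)$.

The ratio $x=u/v$ starts at 2 and obeys

$$\dot x=-v\big[(N-2)x^2+(4-N)x+4\big].$$

For $2\le N\le21$ the bracket is positive on $x\ge0$: this is clear for $N\le4$, and otherwise the discriminant $N^2-24N+48$ is negative. Also $d(1/v)/d\tau=6x+N\le N+12$. Hence $u$ reaches zero at a finite time $\tau_*$, with $v>0$ and $\dot u<0$.

By continuity, choose $g$ so that $8\sum_{j\ge2}B_j=\tau_*-A_2\eta$. For large $A_2$, this gives $u_n\asymp A_2\eta$. At every step it gives $u_j\ge cA_2\eta$ and $2v_j-u_j\ge-C\eta$, so that

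$$Q_{j,e}\ge cA_2\eta\,|\psi_e|^4.\tag{18}$$

It remains to propagate (9) and (10). For the fields in question, $\Theta_j(\psi,b_j)=(\psi,b_{j-1})$. Since $\psi$ has no zero mode, the discarded part of $U_1^{[2]}$ is at most $C\delta\mu^2|b_{j-1}|^2$ per site. These terms sum over $j$ to $C|b|^2$.

By (12) and (15), replacing $X'\circ\Theta_j$ by $X_j$ costs at most $C\eta a_j^2\sum_{|\psi_x|>3a_j}|\psi_x|^2$. By (18), $Q_j^a-Q_j^{a_j}$ is at least $cA_2\eta a_j^2$ times the same sum. For large $A_2$, this proves (9).

Both differences together are at most $\frac12\mathcal P_j$. By Jensen's inequality, (10) then only requires a bound on $\langle\mathcal P_{j-1}[\psi+\zeta]\rangle$. With $d=(|\psi|-a_j/4)_+$,

$$(|\psi+\zeta|-a/4)_+\le d+C\eta\bar d+(|\zeta-\langle\zeta\rangle|-a/8)_+ .$$

The sub-Gaussian bound now gives

$$\langle\mathcal P_{j-1}\rangle\le C_0L^{-2}\mathcal P_j+C\mu_j^4e^{-c(n+1-j)/\eta}|\Lambda|.$$

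Since $\mu_j^4=L^{4(n-j)}\mu_n^4$, the last terms sum to the stated $e_n$. ∎

The flow has brought $u$ close to zero. The remaining modes now produce a barrier, by the mechanism of Ref. [17]. From here on, fields and moments are measured in units of $\mu_n$, $\lambda$ and squared masses in units of $\mu_n^2$, and energies per site in units of $\mu_n^4$. Thus $a:=a_n=\eta^{1/2}$.

Decompose $M_x=M_0+\sqrt2\,\mathrm{Re}(\Phi_Me^{iKx})$. In the thermodynamic limit, define

$$F(M)=P(\beta\lambda M)-\tfrac12\beta\lambda|M|^2 .$$

**Lemma 2.** *There is a closed interval of $\beta$, and for each $\beta$ in it a mass $m\in[m_0,2m_0]$, with $m=m_0$ and $m=2m_0$ at the two ends, such that the following holds. For $m_0^2/2\le\lambda\le m^2$, put $\Phi=\sqrt\beta\lambda\Phi_M/(\hat J(0)m^2)$. There are $F_0$, $c_1>0$ and $r=m^2(m^2/\lambda-1)+O(\mu_n^2)$ such that:*

*(i) $F(0)\ge F_0-o(\eta^5)$, and some $M$ has $F(M)\ge F_0-\frac12rm^2+c_1\delta m^3$.*

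*(ii) The function $\mathcal V=F_0-F-\frac12r|\Phi|^2-\frac14\beta\lambda|M_0|^2$ satisfies*

$$\mathcal V\ge-C\delta|\Phi|^4/m-o(\eta^5)\qquad\text{for }|\Phi|\le cm,\tag{19}$$

$$\mathcal V\ge c\,|\Phi\cdot\Phi|^2\min(1,m^2/|\Phi|^2)-o(\delta)(\delta+|\Phi|^2)\qquad\text{for all }M.\tag{20}$$

*Proof.* Use the momentum $p=(\ell_n(k_\perp\mp K),R_nk_z)$, for which the density of modes is of order $\delta\,d^3p$. The bound on $y_n$, with the symmetry cancellation used for (7), gives $|\hat q_n-\nu_n|\le C\delta p^2$.

Absorb $q_n-\nu_n+m^2-m_0^2$ into the inverse of the remaining covariance $\chi_nG$, and call the new covariance $D$. It is supported on $|p|\le C$. It obeys $\hat D\le C/(m^2+p^2)$, and the reverse bound holds for $|p|\le1$.

Wick ordering $Q=Q_n$ with respect to $D$ requires a mass counterterm of size $O(\delta)$, with a constant independent of $A_1$. For large $A_1$, Lemma 1 therefore gives an interval of $\beta$ on which the leftover mass term equals this counterterm at $p=0$, with $m$ running from $m_0$ to $2m_0$. The variation of the counterterm with $p$ is $O(\delta L^{-n})$.

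By (8) and (14), $|X_n|\le C\sum_x(\delta|T_a\Psi_x|^4+|T_a\Psi_x|^6)$. Up to a constant, the remaining part of $Y_n$ is thus a sum over bonds of

$$:\!Q_e\!:-(Q_e-Q_e^a),\tag{21}$$

with an error of at most $C\eta^6+\varrho(\psi_e)$ per bond, where $\varrho(\psi)=C|\psi|^6/(1+|\psi|^4/\delta)$.

The mean of the Gaussian field is now the plane wave with amplitude $\Phi$. The Gaussian factors in (4) combine with $-\frac12\beta\lambda|\Phi_M|^2$ to give $-\frac12r|\Phi|^2$. The uniform field contributes at most $C\mu_n^2\delta^{-2}\lambda^2|M_0|^2$, which is less than $\frac14\beta\lambda|M_0|^2$. It remains to estimate the Gaussian integral of (21).

For (i), take $M_0=0$ and use (10) with the Gibbs variational inequality. The terms $\mathcal P_n$, $e_n$ and $Q-Q^a$ are exponentially small in $1/\eta$, and $\varrho$ contributes $O(\eta^6)$. The trial covariance $D$ gives the bound on $F(0)$.

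Next take $\Phi=m(1,i,0,\dots)/\sqrt2$. The complex field $\psi^1+i\psi^2$ is then a single plane wave, at $K$ or at $-K$. In the trial state, add $\theta m^2$ to $D^{-1}$ for the modes of this complex field near the opposite corner, where $0<\theta<1$.

The variance of these modes falls by at least $c\theta\delta m$. They couple to $|\Phi|^2$ with coefficient $2u_n+4v_n\ge c$. The relative entropy per site is at most $C\theta^2\delta m^3$. The trial free energy per site is therefore at most

$$u_nm^4-c\theta\delta m^3+C\theta^2\delta m^3+O(\eta^6).$$

Here $u_nm^4\le C(A_2/A_3)\delta m^3$. Choosing $\theta$ small and then $A_3$ large proves (i).

For (ii), use the following form of the Bakry–Émery inequality [16]. If a Gaussian has covariance $D'$ and $D'^{1/2}Z''D'^{1/2}\ge-\frac12$ everywhere, then

$$-\log\mathbb E\,e^{-Z}\ge\mathbb E Z-\mathbb E(\nabla Z,D'\nabla Z).\tag{22}$$

It is the logarithmic Sobolev inequality for the tilted measure, tested on the Gaussian. Also, since $Q_e$ is a nonnegative quartic form,

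$$|\nabla Q_e^a|^2\le C\min(|\psi_e|^2,a^2)\,Q_e^a.\tag{23}$$

Split $D=D^>+D^<$ at $|p|=p_0=\eta^{1/10}$. Let $w$ be (21) minus $\varrho$. Its Hessian is $O(\eta)$, while $\hat D^>\le Cp_0^{-2}$. By (22), integrating $D^>$ leaves at least the sum over bonds of $w'=\mathbb Ew-Cp_0^{-2}\mathbb E|\nabla w|^2$. The claim is that, for $a'=cm$ with $c$ small,

$$w'\ge w''-o(\eta^5),\qquad w'':=\ :\!Q_e\!:_<-(Q_e-Q_e^{a'}).\tag{24}$$

The Wick ordering here refers to $D^<$.

For $|\psi_e|\le a/2$, the cutoff $a$ has an exponentially small effect. Then $w'$ falls short of $:\!Q_e\!:_<$ by at most

$$C|\psi_e|^6+Cp_0^{-2}\big(|\psi_e|^2Q_e+\delta|\psi_e|^4+\eta^6\big).$$

This is $o(\eta^5)$ for $|\psi_e|\le2a'$. For $2a'\le|\psi_e|\le a/2$, it is at most $\frac12Q_e+o(\eta^5)$ by (18), whereas $Q_e-Q_e^{a'}\ge\frac34Q_e$.

For $|\psi_e|\ge a/2$, (23) gives $w'\ge\frac12Q_e^a-C\delta|\psi_e|^2$, and $w''\le C\delta|\psi_e|^2$. There $Q_e^a\ge cA_2\delta|\psi_e|^2$. The constants in these last comparisons do not depend on $A_2$ or $A_3$. This proves (24).

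The Hessian of $w''$ is $O(a'^2+\delta p_0)$, so (22) applies again with $D^<$. The variance is now $O(\delta p_0)$, which is much smaller than $a'^2$. For $|\Phi|\le a'/4$, the cutoff $a'$ therefore has an effect smaller than any power of $\eta$.

The first term of (22) is then $Q(\Phi)\ge0$ per site. Expanded in Wick monomials, the second is at most

$$Cm^{-2}|\Phi|^2Q(\Phi)+C\big(|\Phi|^4I_2+|\Phi|^2I_3+I_4\big),$$

where $I_k$ is the sum of $|D^<(x)|^k$ over sites, in the present units. The Parseval, Hausdorff–Young and Schwarz inequalities give, respectively,

$$I_2\le C\delta/m,\qquad I_4\le C\delta^3,\qquad I_3\le C\delta^2m^{-1/2}.$$

For $|\Phi|\le cm$, the term containing $Q(\Phi)$ is absorbed by $Q(\Phi)$ itself. This gives (19).

For arbitrary $\Phi$, the same inequality, with (23) at $a'$, gives $\frac12Q^{a'}-C\delta p_0(\delta+|\Phi|^2)$ per site. This gives (20).

All bounds are uniform in the torus. Finite-volume pressures converge uniformly on compact sets, so the statements pass to the limit along subsequences. ∎

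Define $\lambda_1(\beta)<m^2$ by $r=c_1\delta m$, and restrict $\lambda$ to $[m_0^2/2,\lambda_1]$. By (19), $r|\Phi|^2/4$ dominates the quartic term for $|\Phi|\le c_2m$. Lemma 2 then shows that every $M$ with $F(M)\ge\max F-\eta^6$ is of one of two kinds:

- *disordered*, with $|M|=o(\eta)$;
- *ordered*, with $|M|\ge c\eta$, $|M_0|=o(|M|)$ and $|\Phi_M\cdot\Phi_M|=o(|M|^2)$.

The conditions for an ordered $M$ say that it is close to a $120°$ triple. By (20), only the disordered kind occurs for $\lambda\le0.9m^2$. By (i), only the ordered kind occurs at $\lambda_1$. In particular, the two ends of the interval of $\beta$ are distinct.

This gap must now be transferred to the model (3) at finite $R$. The approach follows Refs. [10,18]. An extra step is needed because the three families of row reflections of the triangular lattice are not available together on the usual torus.

A *cell* is an elementary triangle times two consecutive blocks of $\ell$ layers, with moments $M$ and $M'$. Its deficit is

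$$\mathcal D=\max F-\tfrac12\big(F(M)+F(M')\big)+\tfrac18\beta\lambda|M-M'|^2 .$$

Call the cell *bad* if $\mathcal D>\varepsilon'$. "Periodic" will mean invariant under planar translations and under the shift by $\ell$ layers. Let $\Sigma$ be the mean of $S_x\cdot(\kappa_R*S)_x$ in a periodic state.

**Lemma 3.** *Let $\varepsilon',\alpha>0$. Take $\ell$, and then $R$, large enough, uniformly in the above range of $(\beta,\lambda)$. In every periodic Gibbs state, any $k$ given cells are all bad with probability at most $2\alpha^k$. Moreover $|\Sigma-\langle|M|^2\rangle|\le\alpha$.*

*Proof.* Fix a finite axial period, and treat each chain as a single variable. Give each triangle a weight from a finite family of functions of its three chains, bounded above and away from zero. These weights include half of the planar bond energies. Row reflections preserve the three sublattices, so they carry a weight to the same weight.

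The first claim is that the pressure of a periodic assignment of weights is at most the average of the pressures of the corresponding constant assignments. Normalize the latter to zero.

Bound the partition function by the product of the norms of the row-to-row transfer operators $\mathsf T$. Since $\|\mathsf T\|^2=\|\mathsf T\mathsf T^*\|$, the pressure is at most that of some one strip repeated by reflection. In that assignment, the weight is constant along lines perpendicular to the strip. A strip in a second lattice direction then meets the same sequence of weights, each twice in succession.

After $i$ repetitions of this step, the assignment consists of constant stripes of width of order $2^i$. Its pressure is $O(2^{-i})$, which proves the claim. Any assignment in a box can be repeated periodically. So the same bound holds in a box, up to a boundary term that is uniform in the assignment.

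Along the axis, $J_\parallel$ is reflection positive, being a positive sum of exponentials [19]. Combine the first claim with the axial chessboard estimate [19]. For positive weights $f_c$ from a finite family, on cells with the same vertical parity, this gives

$$\Big\langle\prod_cf_c\Big\rangle\le e^{o(\mathrm{volume})}\prod_c\|f_c\|.$$

Here $\log\|f\|$ is the change in pressure per cell when $f$ is reflected into every such cell.

Take $f=\exp[-A\ell\,\mathrm{dist}((M,M'),(M_*,M_*'))]$, with $A$ large. Since $0\le\hat\kappa_R\le1$, replacing spins by their averages over a cell bounds the $\kappa_R$ term by $\frac12\beta\lambda|(M+M')/2|^2+O(\ell/R)$ per site.

Insert the fields $\beta\lambda M_*$ and $\beta\lambda M_*'$ in the corresponding slabs. Decouple the slabs in the reference system, at a cost $O(1/\ell)$ per site. The factor $f$ absorbs the deviations of $(M,M')$ from $(M_*,M_*')$. The pressure with $f$ in every cell is therefore at most

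$$\max F-\mathcal D(M_*,M_*')+O(1/\ell+\ell/R).$$

Positivity of $\hat\kappa_R$ also shows that the true pressure is at least $\max F$. Each cell accounts for $\ell$ sites. Cover the bad values of $(M,M')$ by small balls, whose number is independent of $\ell$. At least half of any set of cells share a parity. For large $\ell$, any $k$ cells are thus all bad with probability at most $e^{o(\mathrm{volume})}\alpha^k$.

To pass to an arbitrary periodic Gibbs state, place disjoint translates $E_i$ of the event on a periodic array. Expand $\exp\sum_i1_{E_i}=\prod_i(1+(e-1)1_{E_i})$. The variational principle [14] then gives

$$\mathrm{Prob}(E)\le\log\big(1+(e-1)\alpha^k\big)\le2\alpha^k.$$

Finally, $\Sigma\le\langle|M|^2\rangle+O(\ell/R)$. Replace $\kappa_R$ by the average over each block. The same chessboard computation bounds the pressure of this modified model by $\max F$, plus an error that vanishes as $\ell\to\infty$. Using the given state as a trial state for it gives the reverse inequality. ∎

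*Proof of the Theorem.* For small $\varepsilon'$, the two halves of a good cell are both disordered or both ordered. For $N=2$, ordered cells are further classified by their chirality. Two good cells that share a block or a side face have the same type, because two of the three moments already determine it.

The cells form the graph (honeycomb)$\times\mathbb Z$. Two good cells that are not joined by a chain of good cells are separated by a connected contour of bad cells [20]. Lemma 3 and the Peierls argument make this improbable, uniformly in their distance. Hence in each ergodic Gibbs state one type has probability as close to 1 as desired.

Such a state obeys (a) or (b), with $\sigma=c\eta\mu_n$ in the original units. By Lemma 3, there are fixed numbers $\Sigma_1<\Sigma_2$ such that $\Sigma\le\Sigma_1$ in disordered states and $\Sigma\ge\Sigma_2$ in ordered states.

Let $\lambda_t(\beta)$ be the supremum of those $\lambda\le\lambda_1$ at which a disordered state exists. Taking limits of states from both sides shows that the two kinds coexist at $\lambda_t$. Since $0.9m^2\le\lambda_t\le m^2$, the function $\lambda_t$ takes different values at the two ends of the interval of $\beta$.

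Take periodic Gibbs states at $(\beta,\lambda_t)$ and at $(\beta',\lambda_t')$. Let $e$ and $e'$ be their energies per spin, both computed with the first Hamiltonian. Adding the two variational inequalities gives

$$(\beta'-\beta)(e-e')+\tfrac12\beta'(\lambda_t'-\lambda_t)(\Sigma'-\Sigma)\ge0 .$$

Choose one state ordered and the other disordered, so that the second term is not positive. Then

$$|\lambda_t'-\lambda_t|\le\mathrm{const}\cdot|\beta'-\beta|\,|e-e'| .$$

In particular $\lambda_t$ is continuous.

Suppose that, at each point of this curve, all periodic Gibbs states had the same energy. Then $e'\to e$ as $\beta'\to\beta$, so $\lambda_t$ would have zero derivative everywhere. This contradicts its values at the two ends.

At some $\beta_t$, therefore, two ergodic states have different energies. Since both kinds are present there, the pair can be chosen with one state of each kind. Fixing $\lambda=\lambda_t(\beta_t)$ in (3) completes the proof. ∎

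The transition found here is induced by fluctuations. Since $\vartheta>0$ away from zero, the mean-field transition of (1) is continuous. The discontinuity comes from the second quartic coupling $v$, whose initial value $u/2$ is set by the triangular frustration and the fixed spin length. With $v=0$, the flow (17) would never bring $u$ to zero. The cubic term that PM associated with the nearby three-state Potts phase is not needed for this mechanism.

The theorem has definite limits. The axial exchange is designed for the proof, and its range is extremely large, although its tail is exponential. The nearest-neighbor model simulated by PM is not covered, and no estimate is offered for CsCuCl$_3$. The order in state (a) is shown to be arbitrarily small relative to that in state (b), but not to vanish exactly. In state (b), long-range order is proved for the XY chirality and not for the spin direction. Nor is a stable chiral fixed point excluded. Indeed the theorem also covers $7\le N\le21$, where such a fixed point is expected [6], and where these models would lie outside its basin.

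In conclusion, a translation-invariant stacked triangular antiferromagnet with nearest-neighbor planes and ferromagnetic chains has been shown to possess a fluctuation-induced first-order transition, for both XY and Heisenberg spins. For this class of Hamiltonians, the behavior inferred by PM from finite-size scaling is now established in the thermodynamic limit.

---

[1] T. Garel and P. Pfeuty, J. Phys. C **9**, L245 (1976); D. Bailin, A. Love and M. A. Moore, J. Phys. C **10**, 1159 (1977).

[2] H. Kawamura, Phys. Rev. B **38**, 4916 (1988); cond-mat/9805134.

[3] M. L. Plumer and A. Mailhot, cond-mat/9605059.

[4] D. Loison and K. D. Schotte, cond-mat/0001134; see also A. Peles *et al.*, cond-mat/0401259.

[5] M. Itakura, cond-mat/0110306; V. T. Ngo and H. T. Diep, J. Appl. Phys. **103**, 07C712 (2008); Phys. Rev. E **78**, 031119 (2008).

[6] B. Delamotte, D. Mouhanna and M. Tissier, Phys. Rev. B **69**, 134413 (2004); M. V. Kompaniets, A. Kudlis and A. I. Sokolov, Nucl. Phys. B **950**, 114874 (2020); C. A. Sánchez-Villalobos and A. Codello, arXiv:2612.37802.

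[7] M. Reehorst, S. Rychkov, B. Sirois and B. C. van Rees, SciPost Phys. **18**, 060 (2025).

[8] P. Calabrese, P. Parruccini, A. Pelissetto and E. Vicari, Phys. Rev. B **70**, 174439 (2004); Y. Nagano, K. Uematsu and H. Kawamura, Phys. Rev. B **100**, 224430 (2019).

[9] P. Ribeca, arXiv:2610.39307.

[10] R. Kotecký and S. B. Shlosman, Commun. Math. Phys. **83**, 493 (1982); A. C. D. van Enter and S. B. Shlosman, Phys. Rev. Lett. **89**, 285702 (2002).

[11] M. Biskup and L. Chayes, Commun. Math. Phys. **238**, 53 (2003); M. Biskup, L. Chayes and N. Crawford, math-ph/0501067.

[12] G. Benfatto *et al.*, Commun. Math. Phys. **59**, 143 (1978).

[13] K. Gawędzki and A. Kupiainen, Commun. Math. Phys. **99**, 197 (1985), following Bleher and Sinai.

[14] B. Simon, *The Statistical Mechanics of Lattice Gases*, Vol. I (Princeton, 1993).

[15] J. Polchinski, Nucl. Phys. B **231**, 269 (1984). For its rigorous use see D. C. Brydges and T. Kennedy, J. Stat. Phys. **48**, 19 (1987), and R. Bauerschmidt and T. Bodineau, Commun. Pure Appl. Math. **74**, 2064 (2021).

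[16] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976); D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators* (Springer, 2014).

[17] S. Coleman and E. Weinberg, Phys. Rev. D **7**, 1888 (1973); B. I. Halperin, T. C. Lubensky and S. Ma, Phys. Rev. Lett. **32**, 292 (1974).

[18] J. L. Lebowitz and O. Penrose, J. Math. Phys. **7**, 98 (1966); M. Biskup and R. Kotecký, math-ph/0505011.

[19] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978); M. Biskup, math-ph/0610025.

[20] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).
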